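\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bN}{\mathbf N}
\newcommand{\bn}{\mathbf n}
\newcommand{\bM}{\mathbf M}
\newcommand{\mm}{\mathbf m}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Hearing the shape of a continuum random tree}
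\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brownian motion on an $\R$-tree is built from a metric and a speed measure. We ask whether both can be recovered from the return probabilities at the root. For an interval this is Krein's theorem, and for general trees it is false. We prove that it is true for almost every realization of the Brownian continuum random tree and of each stable tree. These trees are therefore determined by two spectra, and by the times at which a single Brownian path visits the root. It follows that the macroscopic shape of a large critical Galton--Watson tree, or of a large critical percolation cluster in high dimensions, can be read off from the return probabilities of simple random walk.
\end{abstract}
\maketitle

\section{Introduction and main results}

Let $\nu$ be a finite measure with support $[0,l]$. Consider the diffusion on natural scale with speed measure $\nu$, reflected at both ends, and let $p_t(x,y)$ be its transition density. A classical theorem of Krein says that the single function $t\mapsto p_t(0,0)$ determines $l$ and $\nu$ (see \cite{DM76,KW82}). In the language of Kac \cite{Kac66}, one can hear the shape of a string by listening at one end. This paper proves the same for continuum random trees.

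Brownian motion on the continuum random tree (CRT) was proposed by Aldous \cite{Ald91} and constructed by Krebs \cite{Kre95}. Kigami \cite{Kig95} treated general dendrites. Athreya, Eckhoff and Winter \cite{AEW13} gave an explicit Dirichlet form on every locally compact $\R$-tree, and deduced recurrence criteria and bounds on eigenvalues and mixing times from the geometry. Later work also argues from the tree to the process. The process is the scaling limit of random walks on discrete trees \cite{Cro08,ALW17} and on critical percolation clusters in high dimensions \cite{CCF26}. On the CRT and the stable trees its eigenvalues obey a Weyl law \cite{CH08,CH10}. The constant in that law is deterministic, so it says nothing about the shape of a given realization.

In the opposite direction, there are positive results for trees with finitely many edges, equipped with length measure. Such a tree is determined by spectral data taken at all its leaves, or at all but one \cite{Bel04,AK08}, and by its spectrum if the edge lengths are rationally independent \cite{GS01}. The proofs follow waves that travel along the edges at finite speed. This approach is not available on a continuum tree, where branch points are dense and all mass sits on the leaves. There are also well-known obstructions. Almost every finite tree shares its adjacency spectrum with another one \cite{Sch73}, and return times do not determine a finite rooted graph \cite{BKLRT06}. In fact \emph{no} $\R$-tree is determined among all $\R$-trees by its return probabilities (Example~\ref{Ex:twins}). Randomness may nevertheless restore uniqueness, as Berestycki and Wong \cite{BW23} conjectured for the spectrum of Liouville quantum gravity. We know of no earlier result that recovers a continuum random tree from spectral data.

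We show that, outside a null set, a stable tree is determined by the return probabilities at its root (Theorem~\ref{T:01}). The idea is to regard the high eigenfunctions as sound sources scattered over the tree. Their amplitude decays exponentially on the way to the root, as predicted for vibrations of fractals by Rammal and Toulouse \cite{RT83}. The amplitude at the root thus reveals the height of a source, which to first order gives only the distribution of mass by height. The shape is hidden in the second order. The logarithm of the amplitude fluctuates like a Brownian motion along the path to the source, a phenomenon familiar from random Schr\"odinger operators on the line (see \cite{RV18}). Two sources of similar frequency share these fluctuations for as long as their paths agree. We extract the resulting covariance from the data (Theorem~\ref{T:02}) and then show that it determines the tree (Theorem~\ref{T:03}). An application to random walks on graphs is given in Theorem~\ref{T:04}.

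\subsection{Set-up}
We first fix notation for trees, for the process, and for what is observed.

\medskip
{\bf Trees:} A \emph{tree} $T=(T,r,\rho,\nu)$ is a compact $\R$-tree $(T,r)$ with a root $\rho$ and a finite Borel measure $\nu$. Trees are identified if there is an isometry between them preserving root and measure. With the Gromov--Hausdorff--Prokhorov distance $d_{\rm GHP}$ they form a Polish space $\mathbb T$ \cite{ADH13}. Whenever we do analysis on a tree, $\nu$ has full support and no atoms. We write
\[
 |x|:=r(\rho,x),\qquad h=h(T):=\max_{x\in T}|x|,\qquad \sigma=\sigma(T):=\nu(T).
\]
The arc between $x$ and $y$ is $[x,y]$, and $[\rho,x]\cap[\rho,y]=[\rho,x\wedge y]$. A point $v$ splits $T$ into the tree $T_v:=\{x:v\in[\rho,x]\}$, rooted at $v$, and the tree $T^v:=(T\setminus T_v)\cup\{v\}$, rooted at $\rho$ and marked at $v$. The length measure is denoted by $\lambda$.

\medskip
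{\bf Brownian motion:} Let $\cF$ be the space of functions of the form $f(x)=f(\rho)+\int_{[\rho,x]}\nabla f\,\dd\lambda$ with $\nabla f\in L^2(\lambda)$, and put
\[
 \cE(f,g):=\int\nabla f\,\nabla g\,\dd\lambda .
\]
Brownian motion $B$ is the diffusion associated with $(\cE,\cF)$ on $L^2(\nu)$ \cite{AEW13}. We have dropped the usual factor $\frac12$, which only changes the unit of time. The process has a continuous transition density $p_t(x,y)$ with respect to $\nu$ \cite{Kig12}. Let $0=E_0'<E_1'\le\cdots$ be the eigenvalues of $(\cE,\cF)$.

Let $H$ be the operator of $\cE$ restricted to $\cF_0:=\{f\in\cF:f(\rho)=0\}$. Its eigenvalues are $0<E_1\le E_2\le\cdots$, with real orthonormal eigenfunctions $\phi_j$. By the \emph{eigenvalues of a tree} we mean those of $H$.

\medskip
{\bf The data:} We encode the observations by the sequence $\mm(T)=(m_i)_{i\ge0}$, where $m_0=\sigma$ and
\begin{equation}\label{e:data}
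 m_i:=\int|y_0\wedge y_1|\,|y_1\wedge y_2|\cdots|y_{i-1}\wedge y_i|\;\nu(\dd y_0)\cdots\nu(\dd y_i).
\end{equation}
The following standard facts justify this choice.

\begin{proposition}[Ways of listening]\label{P:data}
Each of the following determines $\mm(T)$:
\begin{itemize}
\item[(i)] the function $t\mapsto p_t(\rho,\rho)$ on any non-empty open interval;
\item[(ii)] $\sigma$ and the two spectra $(E_j)$ and $(E_j')$;
\item[(iii)] $\sigma$ and the law of the hitting time of $\rho$ when $B_0$ has law $\nu/\sigma$;
\item[(iv)] $\sigma$ and the set $\{t\ge0:B_t=\rho\}$, for almost every path of $B$.
\end{itemize}
Conversely, $\mm(T)$ determines $p_t(\rho,\rho)$ for all $t>0$.
\end{proposition}

{\bf Stable trees:} Throughout we fix $\alpha\in(1,2]$ and put
\[
 d:=\frac{\alpha}{\alpha-1}\ge2,\qquad w:=d+1,\qquad t\cdot T:=(T,tr,\rho,t^d\nu)\quad(t>0).
\]
Let $\bN$ be the $\sigma$-finite law of the L\'evy tree with branching mechanism $u^\alpha$ \cite{DLG02,DLG05}. The \emph{$\alpha$-stable tree} $\cT$ has the law $\bN(\,\cdot\mid\sigma=1)$. For $\alpha=2$ it is the Brownian CRT, up to a constant factor in the metric.

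\subsection{Main results}
The central result is an almost sure version of Krein's theorem.

\begin{theorem}[Return probabilities determine the tree]\label{T:01}
There is a Borel map $\Phi:\R^{\mathbb N_0}\to\mathbb T$ such that, almost surely,
\[
 \Phi\big(\mm(t\cdot\cT)\big)=t\cdot\cT\qquad\text{for all }t>0 .
\]
In particular, each observation in Proposition~\ref{P:data} almost surely determines the stable tree as a rooted metric measure space.
\end{theorem}

With observation (ii) this is a two-spectra theorem in the manner of Borg \cite{Bor46}. We do not know whether one spectrum suffices. The next example shows that Theorem~\ref{T:01} has no deterministic counterpart.

\begin{example}[Trees that sound alike]\label{Ex:twins}
Let $T$ be any tree, and let $v$ be such that $T_v\ne\{v\}$. Replace $T_v$ by two copies of itself, both attached at $v$, in which lengths are doubled and masses are halved. For given $f(v)$ and $q>0$, the minimal contribution of each copy to $\cE(f,f)+q\int f^2\dd\nu$ is half that of $T_v$. By \eqref{e:green} below, $p_t(\rho,\rho)$ is unchanged. But $\int|x|\,\nu(\dd x)$ has increased, so the new tree is different. Taking $v=\rho$ shows that in general one cannot even hear the height.
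\end{example}

The proof of Theorem~\ref{T:01} passes through two geometric quantities.

\begin{definition}[Profile, overlap, audibility]
For continuous $f:\R\to\R$, the \emph{profile} and the \emph{overlap} of $T$ are given by
\[
 \sP(f):=\int f(|y|)\,\nu(\dd y),\qquad
 \sQ(f):=\iint f(|y|)f(|y'|)\,|y\wedge y'|\,\nu(\dd y)\nu(\dd y').
\]
A functional of $T$ is \emph{audible} if it agrees $\bN$-a.e.\ with a Borel function of $\mm(T)$.
\end{definition}

\begin{theorem}[Profile and overlap are audible]\label{T:02}
For every $f\in C_c^\infty(\R)$, the functionals $\sP(f)$ and $\sQ(f)$ are audible.
\end{theorem}

\begin{theorem}[Profile and overlap determine the tree]\label{T:03}
Under $\bN$, the tree $T$ is measurable with respect to the completion of the $\sigma$-field generated by $\sP(f)$ and $\sQ(f)$, $f\in C_c^\infty(\R)$.
\end{theorem}

{\bf Random walks on graphs:} Let $G_n$ be random finite connected graphs with roots $\rho_n$, effective resistance metrics $R_n$ and degree measures $\deg$. Let $P_n$ be the transition matrix of simple random walk on $G_n$. For given constants $a_n,b_n>0$ put $\mathcal X_n:=(G_n,R_n/a_n,\rho_n,\deg/b_n)$.

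\begin{theorem}[Hearing the macroscopic shape of a graph]\label{T:04}
Assume that $\mathcal X_n$ converges in law, with respect to $d_{\rm GHP}$, to $\varrho\cdot\cT$ for some positive random variable $\varrho$. Then there are deterministic $\mathbb T$-valued maps $\Phi_n$ such that
\[
 d_{\rm GHP}\Big(\Phi_n\big(\deg(\rho_n),(P_n^i(\rho_n,\rho_n))_{i\ge0}\big),\,\mathcal X_n\Big)\longrightarrow0
 \quad\text{in probability.}
\]
\end{theorem}

\begin{example}[Critical graphs]
The assumption holds for critical Galton--Watson trees conditioned on their size, if the offspring law is in the domain of attraction of an $\alpha$-stable law \cite{Ald93,Duq03}. With $\alpha=2$ it holds for uniform spanning trees of tori of dimension at least five \cite{ANS24}. It also holds for critical percolation clusters in high dimensions conditioned to be large, by work of Blanc-Renaudie and Hutchcroft and of Cabezas, Croydon and Fribergh; see \cite[Theorems~1.3 and~2.1]{CCF26}.
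\end{example}

\subsection{Outline}
Section~\ref{S:prelim} collects facts on spectral data and stable trees. In Section~\ref{S:aver} we show that an eigenvalue behaves like a Lebesgue-typical energy along the path from the root to its eigenfunction. Section~\ref{S:transfer} describes the attenuation along such a path. In Section~\ref{S:weyl} we show that the eigenfunctions are spread according to $\nu$, with an error smaller than the fluctuations we wish to observe. These results are combined in Section~\ref{S:audible} to prove Theorem~\ref{T:02}. Theorems~\ref{T:03} and~\ref{T:01} are proved in Section~\ref{S:recon}, and Theorem~\ref{T:04} in Section~\ref{S:graphs}. The letters $c$ and $C$ denote positive constants that may change from line to line.

\section{Spectral data and stable trees}\label{S:prelim}

This section contains the deterministic identities and the known properties of stable trees that we shall use.

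\subsection{The Weyl function (Proof of Proposition~\ref{P:data})}
Define $J:L^2(\nu)\to L^2(\lambda)$ by $Jf(v):=\int_{T_v}f\,\dd\nu$. Its adjoint is $J^*g(x)=\int_{[\rho,x]}g\,\dd\lambda$, so $H^{-1}=J^*J$. This operator has kernel $|x\wedge y|$. Hence
\begin{equation}\label{e:trace}
 \sum_jE_j^{-1}=\int|x|\,\nu(\dd x)\le\sigma h,\qquad \nabla\phi_j(v)=E_j\int_{T_v}\phi_j\,\dd\nu .
\end{equation}
We always use this version of $\nabla\phi_j$. The operator $K:=JJ^*$ on $L^2(\lambda)$ has kernel $\nu(T_v\cap T_{v'})$. Its non-zero eigenvalues are the $1/E_j$, with orthonormal eigenvectors $E_j^{-1/2}\nabla\phi_j$. To each eigenfunction we attach a \emph{wave number}, an \emph{amplitude}, and a probability measure describing its location:
\begin{equation}\label{e:kbp}
 k_j:=E_j^{1/w},\qquad \beta_j:=\int\phi_j\,\dd\nu,\qquad \pi_j(\dd v):=E_j^{-1}\nabla\phi_j(v)^2\,\lambda(\dd v).
\end{equation}
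Since $m_i=\sum_j\beta_j^2E_j^{-i}$, the sequence $\mm(T)$ determines the compactly supported measure $\sum_j\beta_j^2\delta_{1/E_j}$.

If $z\in\mathbb C$ is not an eigenvalue, then $u_z:=(1-zH^{-1})^{-1}\one$ is the unique $u\in\cF$ with $u(\rho)=1$ and $\nabla u=zJu$. The \emph{Weyl function} of $T$ is
\begin{equation}\label{e:weyl}
 M_T(z):=z\int u_z\,\dd\nu=\sum_j\beta_j^2\frac{zE_j}{E_j-z}=z\sigma+z^2\sum_j\frac{\beta_j^2}{E_j-z}.
\end{equation}
We put $M_T(z):=\infty$ at eigenvalues. Scaling gives $M_{t\cdot T}(z)=t^{-1}M_T(t^wz)$. By Fubini's theorem, with $\cE$ extended bilinearly to complex functions,
\begin{equation}\label{e:parts}
 \cE(u_z,f)-z\int u_zf\,\dd\nu=-M_T(z)f(\rho),\qquad f\in\cF .
\end{equation}
For $q>0$ this identifies $-u_{-q}/M_T(-q)$ as the $q$-resolvent density of $B$ at $\rho$. Therefore
\begin{equation}\label{e:green}
\begin{aligned}
 \Big(\int_0^\infty e^{-qt}p_t(\rho,\rho)\,\dd t\Big)^{-1}&=-M_T(-q)\\
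 &=\min\Big\{\cE(f,f)+q\int f^2\dd\nu:\ f\in\cF,\ f(\rho)=1\Big\}.
\end{aligned}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{P:data}]
Near zero $M_T(z)=\sum_im_iz^{i+1}$, and $p_t(\rho,\rho)$ is analytic in $t>0$. Thus \eqref{e:green} gives (i) and the converse. The numbers $1/E_j'$, $j\ge1$, are the eigenvalues of the compression of $H^{-1}$ to the functions of mean zero. Cramer's rule for Fredholm determinants then yields
\[
 M_T(z)=z\sigma\,\frac{\prod_{j\ge1}(1-z/E_j')}{\prod_{j\ge1}(1-z/E_j)},
\]
which gives (ii). By Kac's moment formula, the $i$th moment of the hitting time in (iii) is $i!\,m_i/\sigma$. Finally, by the ergodic theorem, the law in (iii) is the long-run empirical distribution of the waiting time until the next visit to $\rho$. This gives (iv).
\end{proof}

\subsection{Decompositions of stable trees}
We use four known facts.

\medskip
{\bf (S1) Scaling} \cite{DLG02,DLG05}. We have $\bN=c\int_0^\infty\PP(t\cdot\cT\in\cdot\,)\,t^{-d}\dd t$. Thus $\bN[\Psi(t\cdot T)]=t^{d-1}\bN[\Psi(T)]$ and $\bN(\sigma>x)=cx^{-1/\alpha}$. The measure $\nu$ has full support and no atoms, and is carried by the leaves. Moreover $\bN(h>1)<\infty$, and $\E[h(\cT)^2]<\infty$ by \cite{DW17}.

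\medskip
{\bf (S2) Levels} \cite[Section~4]{DLG05}. We have $\nu=\int_0^\infty\ell^a\dd a$, where $\ell^a$ is a finite measure on $\{|x|=a\}$ and $a\mapsto\ell^a$ is weakly c\`adl\`ag. The closures of the components of $\{|x|>a\}$ are called the \emph{subtrees above level $a$}. Fix $a>0$. Then $\ell^a$ is the limit, as $\varepsilon\to0$, of the counting measure on the roots of those subtrees that have height at least $\varepsilon$, divided by $\bN(h>\varepsilon)$. Given the part of $T$ below level $a$, the subtrees above level $a$ with their roots form a Poisson process of intensity $\ell^a\otimes\bN$.

If $\alpha<2$, branch points are dense. In this case $\ell^a-\ell^{a-}$ is a positive multiple of $\delta_v$ if there is a branch point $v$ at height $a$, and is zero otherwise. If $\alpha=2$, the total level masses of a Poisson forest of intensity $y\bN$ form Feller's diffusion, a continuous martingale $Z$ with $Z_0=y$ and $\dd\langle Z\rangle_a=2Z_a\dd a$.

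\medskip
{\bf (S3) Spinal decomposition} \cite[Theorem~4.5]{DLG05}. Define a measure $\bn$ on trees as follows. If $\alpha=2$, then $\bn:=2\bN$. If $\alpha<2$, choose $y$ according to $c_\alpha y^{-\alpha}\dd y$, where $c_\alpha=\alpha(\alpha-1)/\Gamma(2-\alpha)$, and glue the trees of a Poisson forest of intensity $y\bN$ at their roots. In both cases
\begin{equation}\label{e:bush}
 \bn[\Psi(t\cdot\cB)]=t\,\bn[\Psi(\cB)],\qquad \bn(\sigma>x)=cx^{-1/d}.
\end{equation}
Let $(x_i,\cB_i)$ be the points of a Poisson process of intensity $\dd x\otimes\bn$. Let $\cT_a$ be the interval $[0,a]$, rooted at $0$, marked at $a$ and carrying no mass, with the \emph{bush} $\cB_i$ attached at $x_i$ whenever $0<x_i<a$. Then $t\cdot\cT_a$ has the law of $\cT_{ta}$, and for measurable $\Psi\ge0$,
\begin{equation}\label{e:leaf}
 \bN\Big[\int\nu(\dd y)\,\Psi(T^y)\Big]=\int_0^\infty\dd a\,\E[\Psi(\cT_a)].
\end{equation}

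{\bf (S4) Self-similarity} (\cite[Corollary~10]{HPW09}; for $\alpha=2$ this is \eqref{e:leaf} conditioned on $\sigma=1$). Remove from $\cT$ the arc from the root to a $\nu$-distributed leaf. The closures of the remaining components are $\Delta_i^{1/d}\cdot\cT^{(i)}$, where the $\cT^{(i)}$ are independent copies of $\cT$, independent of the masses $(\Delta_i)$. The masses have the Poisson--Dirichlet law with parameters $(1/\alpha,1/d)$. In particular \cite{PY97}, they sum to one, a size-biased pick from them has the law of $U^d$ with $U$ uniform on $[0,1]$, and $\E[(\sum_i\Delta_i^p)^2]<\infty$ for $p>1/\alpha$.

\medskip
We record two consequences. The length measure is the integral over $a$ of the counting measure on the roots of the subtrees above level $a$. These roots are distinct for all but countably many $a$. So (S2), Mecke's formula and \eqref{e:leaf} give the \emph{cut formula}
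\begin{equation}\label{e:cut}
 \bN\Big[\int\lambda(\dd v)\,\Psi(T^v,T_v)\Big]=\int_0^\infty\dd a\int\bN(\dd S)\,\E[\Psi(\cT_a,S)].
\end{equation}

Next let $\bM(\dd T,\dd y,\dd y'):=\bN(\dd T)\nu(\dd y)\nu(\dd y')$. We call $[\rho,y\wedge y']$, $[y\wedge y',y]$ and $[y\wedge y',y']$ the \emph{legs} $0$, $1$ and $2$. Apply \eqref{e:leaf} to $y$. Then apply Mecke's formula to the bush containing $y'$ and, if $\alpha<2$, to the tree of that bush containing $y'$. Finally apply \eqref{e:leaf} to $y'$. This gives the following description.

\medskip
{\bf (S5) Two leaves.} Under $\bM$, the lengths $(a_0,a_1,a_2)$ of the legs are distributed according to Lebesgue measure. An independent extra bush $\cB_*$ with a $\sigma$-finite law sits at $y\wedge y'$; it is trivial if $\alpha=2$. Given $(a_0,a_1,a_2,\cB_*)$, the legs with their bushes are independent and distributed as $\cT_{a_0}$, $\cT_{a_1}$ and $\cT_{a_2}$.

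\section{Spectral averaging}\label{S:aver}

An eigenvalue depends on the whole tree, so estimates at a fixed energy do not apply to it directly. Here we overcome this difficulty.

\begin{proposition}[Eigenvalues are typical energies]\label{P:aver}
There is $C=C(\alpha)$ such that for all measurable $\Psi\ge0$,
\[
 \bN\Big[\sum_j\int\pi_j(\dd v)\,\Psi(T^v,k_j)\Big]\le C\int_0^\infty\dd a\int_0^\infty\dd k\,k^{d-1}\,\E[\Psi(\cT_a,k)].
\]
\end{proposition}

For random Schr\"odinger operators, bounds of this kind come from averaging over a coupling constant \cite{SW86}. We average over the size of $T_v$ instead, and rotate the scale parameter into the complex plane as in \cite{AC71}. This is done in the next lemma.

\begin{lemma}[Complex scaling]\label{L:rot}
There is $C=C(\alpha)$ such that, whenever $\im\zeta>0$ and $0<\arg z\le\pi/2$,
\[
 \big|\bN\big[(1/M_S(z)-\zeta)^{-1}\big]\big|\le C|z|^{d/w}.
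\]
\end{lemma}

\begin{proof}
Put $\theta_0:=(\pi-\arg z)/w$. For $t\ne0$ with $0\le\arg t\le\theta_0$, define
\[
 I(t):=\bN\big[(t/M_S(t^wz)-\zeta)^{-1}\big].
\]
The point $z':=t^wz$ satisfies $\arg t<\arg z'\le\pi$. Taking $f=\bar u_{z'}$ in \eqref{e:parts} gives
\[
 M_S(z')=z'\int|u_{z'}|^2\dd\nu-\cE(u_{z'},\bar u_{z'}).
\]
Hence $M_S(z')\neq0$ and $\arg M_S(z')\in[\arg z',\pi]$, so $\im(t/M_S(z'))\le0$. The integrand is therefore bounded by $1/\im\zeta$. By \eqref{e:weyl}, also $M_S(z')=O(\sigma(S))$ locally uniformly in $t$. So the integrand is $O(1\wedge\sigma(S))$ locally uniformly in $t$, and this is $\bN$-integrable.

Thus $I$ is continuous on the sector and analytic in its interior. For real $t$, (S1) gives $I(t)=t^{d-1}I(1)$. By Schwarz reflection this identity holds on the whole sector.

Now take $t=|z|^{-1/w}e^{i\theta_0}$, so that $z'=-1$. Put $\kappa(S):=-M_S(-1)>0$. Then $|t/M_S(-1)-\zeta|\ge\im t/\kappa(S)$, and hence
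\[
 |I(1)|\le|t|^{1-d}\,\frac{\bN[\kappa]}{\im t}=\frac{\bN[\kappa]}{\sin\theta_0}\,|z|^{d/w}.
\]
It remains to show that $\bN[\kappa]<\infty$. Let $A:=\{v:|v|\le1,\ h(S_v)\ge1\}$, and define $f$ by $f(\rho)=1$ and $\nabla f=-\one_A$. Then $0\le f\le1$, and $f(x)=0$ if $|x|\ge2$. By \eqref{e:green}, $\kappa\le\lambda(A)+\nu\{|x|\le2\}$. By \eqref{e:cut} and \eqref{e:leaf}, the integral of this bound is $\bN(h\ge1)+2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:aver}]
Fix a realization $T'$ of $\cT_a$, with marked point $v$. Let $T$ be obtained by attaching a tree $S$ at $v$. For $\im z>0$, let $g\in\cF_0(T')$ solve
\[
 \cE(g,f)-z\int_{T'}gf\,\dd\nu=f(v),\qquad f\in\cF_0(T').
\]
The number $\zeta:=g(v)$ does not depend on $S$, and taking $f=\bar g$ shows $\im\zeta>0$.

Write $M:=M_S(z)$, let $u_z$ be the solution on $S$, and put $b:=1/(z(1-M\zeta))$. The function equal to $bu_z-1/z$ on $S$ and to $bMg$ on $T'$ is continuous at $v$. By \eqref{e:parts} it equals $(H-z)^{-1}\one_S$, where $H$ is the operator of $T$. Integrating it over $S$ gives
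\[
 \frac1{1/M-\zeta}=z^2\int_S(H-z)^{-1}\one_S\,\dd\nu+z\sigma(S)
 =\sum_j\Big(\int_S\phi_j\,\dd\nu\Big)^2\frac{zE_j}{E_j-z}.
\]
Since $zE/(E-z)=E^2/(E-z)-E$, the imaginary part of the right side is $\sum_j\nabla\phi_j(v)^2\im\,(E_j-z)^{-1}$. By Lemma~\ref{L:rot}, the measure
\[
 \mu:=\int\bN(\dd S)\sum_j\nabla\phi_j(v)^2\,\delta_{E_j}
\]
satisfies $\int\im\,(E-z)^{-1}\mu(\dd E)\le C|z|^{d/w}$ for $0<\arg z\le\pi/2$. Stieltjes inversion gives $\mu(\dd E)\le CE^{d/w}\dd E$, uniformly in $T'$. Divide by $E$, substitute $E=k^w$, and apply \eqref{e:cut}.
\end{proof}

\section{Attenuation along an arc}\label{S:transfer}

We now express the amplitudes $\beta_j$ through products of random matrices. The matrices are defined in Subsection~\ref{Sub:def}, estimated in Subsection~\ref{Sub:fluct}, and related to the amplitudes in Subsection~\ref{Sub:amp}.

\subsection{Transfer matrices}\label{Sub:def}
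Let $v\in T$, and let $v(x)$ be the point of $[\rho,v]$ at height $x$. The tree $T^v$ consists of $[\rho,v]$ and bushes $\cB_i$ attached at distinct heights $x_i$. Call $k>0$ \emph{regular} for $v$ if $k^w$ is not an eigenvalue of any $\cB_i$. This excludes countably many $k$. For regular $k$ put
\[
 M_i:=k^{-1}M_{\cB_i}(k^w)=M_{k\cdot\cB_i}(1).
\]
By \eqref{e:trace} and \eqref{e:weyl},
\begin{equation}\label{e:small}
 |M_\cB(E)|\le2E\sigma(\cB)\quad\text{if}\quad 0<E\,\sigma(\cB)h(\cB)\le\tfrac12 .
\end{equation}
Hence $\sum_i|M_i|<\infty$, and the linear system
\begin{equation}\label{e:system}
 \varphi(x)=\varphi(0)+k\int_0^x\psi(y)\,\dd y,\qquad \psi(x)=\psi(0)-\sum_{x_i<x}M_i\,\varphi(x_i)
\end{equation}
has a unique solution for each initial value. Let $A_v(k)\in{\rm SL}_2(\R)$ be the matrix that maps $(\varphi,\psi)(0)$ to $(\varphi,\psi)(|v|)$. It is a limit of finite ordered products of matrices $\big(\begin{smallmatrix}1&kx\\0&1\end{smallmatrix}\big)$ and \emph{shears} $\big(\begin{smallmatrix}1&0\\-M_i&1\end{smallmatrix}\big)$. It depends continuously on $(k,(M_i))\in\R\times\ell^1$, and
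\begin{equation}\label{e:norm}
 \|A_v(k)\|\le e^{k|v|}\prod_i(1+|M_i|).
\end{equation}
On $\cT_a$ we write $A_a(k)$. As a process in $a$ it has stationary independent multiplicative increments, and $A_a(k)$ has the law of $A_{ka}(1)$.

\begin{lemma}[Tail of the shears]\label{L:tail}
For all $y>0$, $\bn(|M_\cB(1)|>y)\le Cy^{-1/d}$.
\end{lemma}

\begin{proof}
Apply the weak type $(1,1)$ inequality for the Hilbert transform to the measure $\sum_j\beta_j^2\delta_{E_j}$, whose mass is $\sigma$. By \eqref{e:weyl}, the set of $k\in[1,2]$ with $|M_{k\cdot\cB}(1)|>y$ has Lebesgue measure at most $C(1\wedge\sigma(\cB)/y)$. Integrate with respect to $\bn$ and use \eqref{e:bush}.
\end{proof}

In particular, a fixed $k$ is almost surely regular on $\cT_a$. For $k=L$ we also get
\begin{equation}\label{e:max}
 \PP\Big(\max_{x_i<a}|M_i|>L^{2d}\Big)\le Ca/L .
\end{equation}

\subsection{Fluctuations}\label{Sub:fluct}
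We use the following theorem of Furstenberg \cite{Fur63} and Le Page \cite{LP82}; see \cite[Part~A, Chapter~V]{BL85} or \cite[Theorem~1.1 and Section~4]{BQ16}. Let $\Pi_n$ be the left product of $n$ independent copies of a random matrix $A\in{\rm SL}_2(\R)$. Assume that $\E\|A\|^s<\infty$ for some $s>0$, that the support of $A$ is unbounded, and that it leaves no non-empty finite set of lines invariant. Then there are $\gamma>0$, $\varsigma>0$ and a continuous function $\omega$ on the projective line such that:
\begin{itemize}
\item $\log\|\Pi_nu\|-\gamma n+\omega(\Pi_nu)$ is a martingale for every $u\ne0$;
\item $(\log\|\Pi_n\|-\gamma n)/\sqrt n$ converges in law to $\mathcal N(0,\varsigma^2)$.
\end{itemize}
We shall check that this applies to $A=A_1(1)$. With the resulting constants and $\mathbf e:=(0,1)^{\mathsf T}$, put
\[
 W(v,k):=\log\|A_v(k)\mathbf e\|-\gamma k|v| .
\]
This is a function of $T^v$ and $k$ only. On $\cT_a$ we write $W(a,k)$.

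\begin{proposition}[Fluctuations of the attenuation]\label{P:fluct}\hfill
\begin{itemize}
\item[(i)] For all $a,k>0$ and all unit vectors $u$,
\begin{gather*}
 \E\big[(\log\|A_a(k)u\|-\gamma ka)^4\big]\le C(1+ka)^2,\qquad
 \big|\E\log\|A_a(k)u\|-\gamma ka\big|\le C,\\
 \E\log\big(\|A_a(k)\|/\|A_a(k)u\|\big)\le C .
\end{gather*}
\item[(ii)] As $L\to\infty$, $L^{-1/2}(\log\|A_a(L)\|-\gamma La)$ converges in law to $\mathcal N(0,\varsigma^2a)$.
\item[(iii)] For every $\varepsilon>0$ there are $\eta>0$ and $C_\varepsilon$ such that, for all $a,L>0$ and $s\in[1,1+\eta]$,
\[
 \E\big[(W(a,sL)-W(a,L))^2\big]\le\varepsilon^2La+C_\varepsilon .
\]
\end{itemize}
\end{proposition}

\begin{proof}
We first check the hypotheses for $A_1(1)$. By Lemma~\ref{L:tail}, for $s<1/d$,
\begin{equation}\label{e:mom}
 \E\prod_{x_i<1}(1+|M_i|)^s=\exp\bn\big[(1+|M_\cB(1)|)^s-1\big]<\infty .
\end{equation}
Together with \eqref{e:norm}, this is the moment condition.

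For every bush the function $k\mapsto M_{k\cdot\cB}(1)$ has a pole. By scaling, $\bn(|M_\cB(1)|>y)>0$ for all $y$. Insert into $\cT_1$, at a uniform height $x$, an independent bush with law $\bn(\,\cdot\mid|M_\cB(1)|>y)$. The law of the result is absolutely continuous with respect to that of $\cT_1$. The insertion changes $A_1(1)=A'A_x(1)$ into $A'\,\Xi\,A_x(1)$, where $\Xi$ is a shear of norm at least $y$. As $y$ is arbitrary, the support is unbounded.

If the support left a non-empty finite set $V$ of lines invariant, then $\Xi$ would almost surely preserve $A_x(1)V$. The only line with a finite orbit under $\Xi$ is $\R\mathbf e$. So \eqref{e:system} would have a non-zero solution with $\varphi=0$ almost everywhere on $[0,1]$, which is impossible.

(i), (ii) By scaling we may take $k=1$ in (i). For integer $a$, the first two bounds follow from the martingale property and Burkholder's inequality. By \eqref{e:norm} and \eqref{e:mom}, the fractional part of $a$ contributes an error with bounded moments. This proves the first two bounds, and also (ii). For any matrix $A$, the average of $\log\|Au\|$ over the unit circle is at least $\log\|A\|-\log2$. Hence $\E\log\|A_a(1)\|\le\gamma a+C$, and the third bound follows.

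(iii) By scaling we may take $L=1$. Let $s\in[1,2]$ and $D(a):=W(a,s)-W(a,1)$. Fix $b\ge1$ and put $\delta_i:=D(ib)-D((i-1)b)$. For a unit vector $u$, let $Y:=\log(\|A_b(s)\|/\|A_b(s)u\|)\ge0$. By (i), $\E Y\le C$ and $\E Y^4\le Cb^2$. By H\"older's inequality, $\E Y^2\le Cb^{2/3}$. Conditioning on the bushes below height $(i-1)b$, we obtain
\[
 \E\delta_i^2\le Cb^{2/3}+C\,\E\Big[\big(\log\|A_b(s)\|-\log\|A_b(1)\|-\gamma(s-1)b\big)^2\Big].
\]
By \eqref{e:small}, $s\mapsto A_b(s)$ is almost surely continuous at $s=1$. Fourth moments are bounded, so the last expectation tends to zero as $s\to1$. Thus there is $\eta=\eta(b)>0$ such that $\E\delta_i^2\le Cb^{2/3}$ for all $i$ and all $s\le1+\eta$.

By (i), for $i\le l$ the conditional mean of $D(lb)-D(ib)$, given the bushes below height $ib$, is bounded by a constant. Therefore
\[
 \E D(lb)^2=\sum_{i\le l}\E\big[\delta_i^2+2\delta_i\big(D(lb)-D(ib)\big)\big]\le Clb^{2/3}.
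\]
Using (i) for the last incomplete block, we get $\E D(a)^2\le Cab^{-1/3}+Cb$. Now choose $b$ large.
\end{proof}

\subsection{The apparent height of an eigenfunction}\label{Sub:amp}
An observer at the root would estimate the height of the $j$th eigenfunction by
\begin{equation}\label{e:X}
 X_j:=-\frac{\log|\beta_j|}{\gamma k_j}.
\end{equation}
The error in this estimate is essentially $W/(\gamma k_j)$.

\begin{lemma}[Apparent height]\label{L:height}
For $\bN$-a.e.\ $T$, all eigenvalues are simple and all $\beta_j$ are non-zero. Moreover, there is $C_T<\infty$ such that, whenever $k_j\ge2$,
\[
 \int\pi_j(\dd v)\,\Big|X_j-|v|-\frac{W(v,k_j)}{\gamma k_j}\Big|\le C_T\frac{\log k_j}{k_j}.
\]
In particular, $k_j$ and $X_j$ are audible.
\end{lemma}

\begin{proof}
By Proposition~\ref{P:aver}, for $\bN$-a.e.\ $T$ and all $j$, the number $k_j$ is regular for $\pi_j$-a.e.\ $v$. The exceptional set of trees does not depend on the choice of eigenbasis, because $\sum_j\pi_j\otimes\delta_{k_j}$ does not.

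If $k_j$ is regular for $v$, then on the bush $\cB_i$ the function $\phi_j$ equals $\phi_j(v(x_i))$ times the solution $u_{E_j}$ of that bush. So $E_j\int_{\cB_i}\phi_j\,\dd\nu=k_jM_i\,\phi_j(v(x_i))$. Put $U_j:=(\phi_j,\nabla\phi_j/k_j)^{\mathsf T}$. By \eqref{e:trace}, $x\mapsto U_j(v(x))$ solves \eqref{e:system}, and therefore
\begin{equation}\label{e:U}
 U_j(v)=k_j^d\beta_j\,A_v(k_j)\mathbf e\qquad\text{for $\pi_j$-a.e.\ }v .
\end{equation}
Since $\nabla\phi_j\ne0$ holds $\pi_j$-a.e., we get $\beta_j\ne0$. Thus no eigenfunction has mean zero, which forces the eigenspaces to be one-dimensional. The pairs $(E_j,\beta_j^2)$ can then be read off from the atoms of $\sum_j\beta_j^2\delta_{1/E_j}$, so they are audible.

By the Cauchy--Schwarz inequality, $|\phi_j|\le\sqrt{hE_j}$ and $|\nabla\phi_j|\le E_j\sqrt\sigma$. In the other direction, for all $y>0$,
\[
 \pi_j\{|\nabla\phi_j|\le y\}\le\frac y{E_j}\int|\nabla\phi_j|\,\dd\lambda\le y\int|x|\,|\phi_j(x)|\,\nu(\dd x)\le yh\sqrt\sigma .
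\]
Hence $\int\big|\log\|U_j\|\big|\,\dd\pi_j\le C_T\log k_j$. Take the logarithm of the norm in \eqref{e:U} and divide by $\gamma k_j$.
\end{proof}

\section{A local Weyl law}\label{S:weyl}

At wave number $L$, the signal $W/(\gamma L)$ has size $L^{-1/2}$. We therefore need to know that the eigenfunctions are distributed according to $\nu$ up to a smaller error. Put
\[
 p:=1-\frac3{4d},\qquad\text{so that}\qquad \frac1d\le\frac12\le\frac1\alpha<p<1 .
\]
We start with the total number of eigenvalues. Croydon and Hambly \cite{CH08,CH10} state error terms of this order for the mean and in probability. We need a moment bound, and give a proof along the lines of their recursive argument.

\begin{lemma}[Weyl law]\label{L:weyl}
Let $N(x):=\#\{j:k_j(\cT)^d\le x\}$. There is $c_0\in(0,\infty)$ such that $\E[(N(x)-c_0x)^2]\le Cx^{2p}$ for all $x>0$.
\end{lemma}

\begin{proof}
Note that $N(x)$ counts the eigenvalues in $(0,1]$ of $x^{1/d}\cdot\cT$. Decompose this tree as in (S4) into an arc of length $a\le x^{1/d}h(\cT)$ and subtrees $S_i$. Let $S_i$ have root $\rho_i$, mass $\sigma_i=x\Delta_i$ and height $h_i=\sigma_i^{1/d}h(\cT^{(i)})$. Let $N_i$ be the counting function of $\cT^{(i)}$, and put
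\[
 \zeta(x):=N(x)-\sum_iN_i(x\Delta_i).
\]
Extending functions in $\cF_0(S_i)$ by zero and using the min-max principle, we see that $\zeta(x)\ge0$.

For an upper bound, let $I:=\{i:\sigma_ih_i>\frac14\}$. Choose a finite subset $V$ of the arc that contains its endpoints and all $\rho_i$, $i\in I$. We require each complementary open interval to have length at most $1$ and attached mass at most $\frac14$. This can be done with
\[
 \#V\le\#I+a+3+4\sum_i(\sigma_i\wedge1).
\]
Let $f\in\cF$ vanish on $V$. Suppose that on each $S_i$, $i\in I$, it is orthogonal to the eigenfunctions of $S_i$ with eigenvalue at most $1$. For $i\notin I$ we have
\[
 \int_{S_i}f^2\dd\nu\le2\sigma_if(\rho_i)^2+\frac12\int_{S_i}(\nabla f)^2\dd\lambda,
\]
and $\sum_i2\sigma_if(\rho_i)^2$ is at most half the energy of $f$ on the arc. Thus $\int f^2\dd\nu<\cE(f,f)$ unless $f=0$. By the min-max principle, $\zeta(x)\le\#V$. Since $\#I\le\sum_i(4\sigma_ih_i)^{pd/w}$, this gives
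\[
 \zeta(x)\le C\Big(1+x^{1/d}h(\cT)+x^p\sum_i\Delta_i^p\big(1+h(\cT^{(i)})\big)\Big).
\]
By \eqref{e:trace}, also $\zeta(x)\le N(x)\le x^{w/d}h(\cT)$. Using the first bound for $x\ge1$ and the second for $x<1$, we get $\|\zeta(x)\|_2\le Cx^p$ for all $x$.

Let $g(x):=\E N(x)/x$, so that $g(x)\le Cx^{1/d}$. By (S4), $g(x)=\E\zeta(x)/x+\E g(xU^d)$. We iterate this equation. As $-\log U$ is a standard exponential variable, the result is
\[
 g(x)=\frac{\E\zeta(x)}x+\frac1d\int_0^x\frac{\E\zeta(y)}{y^2}\,\dd y .
\]
Put $c_0:=\frac1d\int_0^\infty y^{-2}\E\zeta(y)\,\dd y<\infty$. It is positive because $N(x)>0$ for large $x$. Then $D(x):=N(x)-c_0x$ satisfies $|\E D(x)|\le Cx^p$.

Finally, $D(x)=\zeta(x)+\sum_iD_i(x\Delta_i)$, where the $D_i$ are independent copies of $D$, independent of $(\Delta_i)$. Fix $X>0$ and let $s:=\sup_{x\le X}x^{-p}\|D(x)\|_2<\infty$. Centering the summands conditionally on $(\Delta_i)$ gives
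\[
 s\le C+C\Big\|\sum_i\Delta_i^p\Big\|_2+s\Big(\E\sum_i\Delta_i^{2p}\Big)^{1/2}.
\]
Since $2p>1$, the last expectation is less than one. So $s$ is bounded uniformly in $X$.
\end{proof}

A \emph{window} is a smooth function $\chi\ge0$ supported in $[1,2]$ and normalized by $c_0d\int\chi(s)s^{d-1}\dd s=1$. Given a window, we define a measure on $T$ by
\begin{equation}\label{e:nuL}
 \nu_L:=L^{-d}\sum_j\chi(k_j/L)\,\pi_j .
\end{equation}

\begin{proposition}[Local Weyl law]\label{P:local}
For every window $\chi$ there are functions $R_L\ge0$ of a tree such that
\[
 |\nu_L(T_v)-\nu(T_v)|\le R_L(T_v)\qquad\text{for all $T$ and $v$,}
\]
and $\bN[R_L;\,\sigma\le n]\le C_{\chi,n}L^{-3/4}$ for all $n$ and $L$.
\end{proposition}

\begin{proof}
First let $L=1$, and write $S=T_v$. With $\vartheta(x):=\chi(x^{-1/w})$ and $\vartheta(0):=0$, we have $\nu_1(S)=\tr(\one_S\vartheta(K))$. Split $L^2(\lambda)$ into functions on $S$ and on $T\setminus S$, and let $K'$ be the block diagonal part of $K$. The block on $S$ is the operator $K_S$ of the tree $S$. For $v'\in S$ and $v''\notin S$, the kernel of $K$ is $\nu(T_{v'})\one_{[\rho,v]}(v'')$. So $K-K'$ has rank at most two.

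Consequently the difference of $Y:=(1+K)^{-1}$ and $Y':=(1+K')^{-1}$ has trace norm at most two. Hence $e^{itY}-e^{itY'}$ has trace norm at most $2|t|$. Now $\vartheta(x)$ is a smooth compactly supported function of $(1+x)^{-1}$. By Fourier inversion, $\vartheta(K)-\vartheta(K')$ has trace norm at most $C_\chi$. It follows that $|\nu_1(S)-\tr\vartheta(K_S)|\le C_\chi$. Since $0\le\vartheta(x)\le C_\chi x$, both terms are also at most $C_\chi\tr K_S\le C_\chi\sigma(S)h(S)$.

Apply this to $L\cdot T$. As $pd/w<1$, the first claim holds with
\[
 R_L(S):=\Big|L^{-d}\sum_j\chi\big(k_j(S)/L\big)-\sigma(S)\Big|+C_\chi L^{-d}\big(L^w\sigma(S)h(S)\big)^{pd/w}.
\]
Under $\bN(\,\cdot\mid\sigma=x)$, the sum over $j$ has the law of $-\int\chi'(s)N(xs^dL^d)\,\dd s$. By Lemma~\ref{L:weyl} and (S1), the conditional mean of $R_L$ is therefore at most $C_\chi L^{-d}(xL^d)^p=C_\chi L^{-3/4}x^p$. Finally $\bN[\sigma^p;\sigma\le n]<\infty$, because $p>1/\alpha$.
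\end{proof}

\section{Hearing profile and overlap (Proof of Theorem~\ref{T:02})}\label{S:audible}

We now study the empirical distribution of the apparent heights. Fix $f\in C_c^\infty(\R)$ and let $F(x):=\int_0^xf$. For a window $\chi$ and $L\ge2$, put
\[
 S_L:=L^{-d}\sum_j\chi(k_j/L)\,F(X_j),\qquad V_L:=L^{-1/2}\int f(|y|)\,W(y,L)\,\nu(\dd y).
\]
The statistic $S_L$ is audible by Lemma~\ref{L:height}. Subsection~\ref{Sub:exp} shows that it is approximately $\sP(F)+V_L/(\gamma\sqrt L)$. Subsection~\ref{Sub:var} shows that $V_L^2$ converges weakly to a multiple of $\sQ(f)$. We work on the sets
\[
 \Omega_n:=\{1/n\le\sigma\le n,\ h\le n\},
\]
equipped with the restriction of $\bN$, which is finite. Constants $C$ may now depend on $f$ and $n$, but not on $\chi$ or $L$.

\subsection{Expansion of the statistic}\label{Sub:exp}

\begin{proposition}[First and second order]\label{P:exp}
Fix $n$.
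\begin{itemize}
\item[(i)] For every window, $S_L\to\sP(F)$ in measure on $\Omega_n$ as $L\to\infty$.
\item[(ii)] For every $\varepsilon>0$ there is a window such that
\[
 \limsup_{L\to\infty}\bN\Big[1\wedge\big|\gamma\sqrt L\,(S_L-\sP(F))-V_L\big|;\,\Omega_n\Big]\le C\varepsilon .
\]
\end{itemize}
\end{proposition}

\begin{proof}
If $\Psi(v,k)$ is a function of $T^v$ and $k$, write
\[
 \langle\Psi\rangle_L:=L^{-d}\sum_j\chi(k_j/L)\int\pi_j(\dd v)\,\Psi(v,k_j).
\]
Proposition~\ref{P:aver} and the normalization of $\chi$ give
\begin{equation}\label{e:dom}
 \bN\big[\langle|\Psi|\rangle_L;\Omega_n\big]\le C\sup\big\{\E|\Psi(a,sL)|:\ a\le n,\ s\in\operatorname{supp}\chi\big\}.
\end{equation}

\emph{Step 1: Taylor expansion.} By Lemma~\ref{L:height},
\[
 \Big|S_L-\Big\langle F(|v|)+f(|v|)\frac{W(v,k)}{\gamma k}\Big\rangle_L\Big|
 \le CC_T\frac{\log L}L\langle1\rangle_L+\frac C{L^2}\langle W^2\rangle_L .
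\]
By \eqref{e:dom} and Proposition~\ref{P:fluct}(i), $\langle1\rangle_L$ and $\langle W^2\rangle_L/L$ are bounded in $L^1(\Omega_n)$. So $\sqrt L$ times the right side tends to zero in measure.

\emph{Step 2: Freezing the wave number.} Put $W(v(x),L):=0$ for $x<0$, and define
\[
 \overline W(v):=\sqrt L\int_{|v|-L^{-1/2}}^{|v|}W(v(x),L)\,\dd x,\qquad
 \Gamma(v):=F(|v|)+f(|v|)\frac{\overline W(v)}{\gamma L}.
\]
Both $\Gamma(v)$ and its derivative $\nabla\Gamma(v)$ along $[\rho,v]$ are functions of $T^v$, and $\Gamma(\rho)=0$. Apply Proposition~\ref{P:fluct}(i) to $W(\cdot,L)$ and to its increments. For $a\le n$ this gives
\begin{equation}\label{e:smooth}
 \E|\overline W(a)-W(a,L)|\le CL^{1/4},\qquad \E|\nabla\Gamma(a)|\le C .
\end{equation}
By \eqref{e:dom} and \eqref{e:smooth}, the $L^1(\Omega_n)$ norm of
\[
 \gamma\sqrt L\,\Big(\Big\langle F(|v|)+f(|v|)\frac{W(v,k)}{\gamma k}\Big\rangle_L-\int\Gamma\,\dd\nu_L\Big)
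\]
is at most $C\delta_L+CL^{-1/4}$, where
\[
 \delta_L:=L^{-1/2}\sup\big\{\E|s^{-1}W(a,sL)-W(a,L)|:\ a\le n,\ s\in\operatorname{supp}\chi\big\}.
\]

\emph{Step 3: Replacing $\nu_L$ by $\nu$.} We integrate by parts, as in the formula for the Kantorovich distance on a tree \cite{EM12}:
\[
 \int\Gamma\,\dd\nu_L-\int\Gamma\,\dd\nu=\int\lambda(\dd v)\,\nabla\Gamma(v)\big(\nu_L(T_v)-\nu(T_v)\big).
\]
The integrand is bounded by $|\nabla\Gamma(v)|\,R_L(T_v)$, a function of $T^v$ times a function of $T_v$. By \eqref{e:cut}, \eqref{e:smooth} and Proposition~\ref{P:local}, the $L^1(\Omega_n)$ norm of the difference is at most
\[
 \int_0^n\E|\nabla\Gamma(a)|\,\dd a\cdot\bN[R_L;\sigma\le n]\le CC_{\chi,n}L^{-3/4}.
\]
The same computation with $\sigma$ in place of $R_L$ justifies the use of Fubini's theorem.

\emph{Step 4: Conclusion.} By \eqref{e:leaf} and \eqref{e:smooth},
\[
 \gamma\sqrt L\Big(\int\Gamma\,\dd\nu-\sP(F)\Big)-V_L=L^{-1/2}\int f(|y|)\big(\overline W(y)-W(y,L)\big)\nu(\dd y)
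\]
has $L^1(\Omega_n)$ norm at most $CL^{-1/4}$. Altogether, $\gamma\sqrt L(S_L-\sP(F))-V_L$ is the sum of a term of $L^1(\Omega_n)$ norm at most $C\delta_L+o(1)$ and a term that tends to zero in measure.

By Proposition~\ref{P:fluct}(i) and \eqref{e:leaf}, $\delta_L$ is bounded and $V_L$ is bounded in $L^1(\Omega_n)$. This proves (i). For (ii), take $\eta\le\varepsilon$ as in Proposition~\ref{P:fluct}(iii) and a window supported in $[1,1+\eta]$. Then $\limsup_L\delta_L\le C\varepsilon$.
\end{proof}

\subsection{The size of the fluctuation}\label{Sub:var}
The variable $V_L$ is a function of the tree, and no further randomness is available to average over. However, $V_L$ is driven by ever smaller bushes as $L$ grows, and these act as fresh randomness.

\begin{proposition}[Weak limit]\label{P:var}
The family $(V_L)_{L\ge2}$ is bounded in $L^4(\Omega_n)$, and $V_L^2\to\varsigma^2\sQ(f)$ weakly in $L^1(\Omega_n)$.
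\end{proposition}

\begin{proof}
By \eqref{e:leaf} and Proposition~\ref{P:fluct}(i),
\begin{equation}\label{e:four}
 \bM\big[L^{-2}W(y,L)^4;\,\Omega_n\big]\le n\int_0^nL^{-2}\,\E W(a,L)^4\,\dd a\le C .
\end{equation}
The first claim follows by H\"older's inequality.

We need a bound on the effect of inserting bushes. Let $A^{(0)},\dots,A^{(l)}$ be independent transfer matrices of arcs of arbitrary lengths. Let $\Xi_1,\dots,\Xi_l\in{\rm SL}_2(\R)$ be fixed, and put $A:=A^{(l)}\Xi_l\cdots\Xi_1A^{(0)}$. Apply the factors to $\mathbf e$ one at a time, and use $\|\Xi_i^{-1}\|=\|\Xi_i\|$ and the third bound in Proposition~\ref{P:fluct}(i). This gives a random variable $Y\ge0$ with $\E Y\le C(l+1)$ such that
\begin{equation}\label{e:junction}
\begin{aligned}
 \sum_i\log\|A^{(i)}\|-\sum_i\log\|\Xi_i\|-Y&\le\log\|A\mathbf e\|\le\log\|A\|\\
 &\le\sum_i\log\|A^{(i)}\|+\sum_i\log\|\Xi_i\| .
\end{aligned}
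\end{equation}

\emph{Step 1: Splitting at the branch point.} We work under $\bM$ and use (S5). Let $A^{[i]}$ be the transfer matrix of leg $i$ at wave number $L$, and put
\[
 \xi^i_L:=L^{-1/2}\big(\log\|A^{[i]}\|-\gamma La_i\big),\qquad i=0,1,2.
\]
Then $A_y(L)=A^{[1]}\,\Xi\,A^{[0]}$, where the shear $\Xi$ is determined by $\cB_*$ and leg $2$. Condition on these and on the three lengths, and apply \eqref{e:junction}. By \eqref{e:max} and \eqref{e:leaf}, $L^{-1/2}\log\|\Xi\|\to0$ in measure. Hence
\begin{equation}\label{e:split}
 L^{-1/2}W(y,L)-\xi_L^0-\xi_L^1\to0,\qquad L^{-1/2}W(y',L)-\xi_L^0-\xi_L^2\to0
\end{equation}
in $\bM$-measure on $\Omega_n$, where the second statement follows by symmetry.

\emph{Step 2: Mixing.} Condition on $(a_0,a_1,a_2,\cB_*)$. By Proposition~\ref{P:fluct}(ii), $\xi_L:=(\xi_L^0,\xi_L^1,\xi_L^2)$ converges in law to a vector $\xi$ of independent centered Gaussians with variances $\varsigma^2a_i$. We claim that the convergence is mixing in the sense of R\'enyi \cite{Ren58}, that is,
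\begin{equation}\label{e:mix}
 \E[\Theta\,g(\xi_L)]\to\E[\Theta]\,\E[g(\xi)]
\end{equation}
for every bounded function $\Theta$ of the bushes and every bounded continuous $g$.

Let $\mathcal G_\varepsilon$ be generated by the finitely many bushes of mass greater than $\varepsilon$ on the legs, with their positions. Let $\tilde\xi_L$ be defined like $\xi_L$ after deleting these bushes. It is independent of $\mathcal G_\varepsilon$. Given $\mathcal G_\varepsilon$, the other bushes have the law of the full Poisson process conditioned to contain no bush of mass greater than $\varepsilon$. This event has positive probability and does not depend on $L$. So \eqref{e:junction} remains valid under the conditional law, with a bound on $\E Y$ that is uniform in $L$.

Apply \eqref{e:junction} on each leg, once with the shears of the deleted bushes and once with identity matrices. Together with \eqref{e:max}, this shows $\xi_L-\tilde\xi_L\to0$ in probability. So \eqref{e:mix} holds for $\mathcal G_\varepsilon$-measurable $\Theta$. Letting $\varepsilon\to0$, it holds in general by martingale convergence.

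\emph{Step 3: Conclusion.} Let $\Theta(T,y,y')\ge0$ be bounded and vanish outside $\Omega_n$. Integrate \eqref{e:mix} over $(a_0,a_1,a_2,\cB_*)$ by dominated convergence, and use \eqref{e:split}. Under the finite measure $\Theta\,\bM$, the pair $L^{-1/2}(W(y,L),W(y',L))$ then converges in distribution to $(\xi^0+\xi^1,\xi^0+\xi^2)$, where $\xi$ is sampled as above given $(T,y,y')$. By \eqref{e:four}, mixed second moments converge too. Since $a_0=|y\wedge y'|$,
\[
 \bM\big[\Theta\,L^{-1}W(y,L)W(y',L)\big]\to\varsigma^2\,\bM\big[\Theta\,|y\wedge y'|\big].
\]
By linearity this extends to signed $\Theta$. Take $\Theta=\Theta_0(T)f(|y|)f(|y'|)$ with $\Theta_0\in L^\infty(\Omega_n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:02}]
Fix a window. By Proposition~\ref{P:exp}(i), a subsequence of $S_L$ converges $\bN$-a.e.\ to $\sP(F)$. So $\sP(F)$ is audible. As $f$ is arbitrary and $\sigma=m_0$, the profile is audible. Since $\nu$ has full support, $h$ is audible, and hence so are the sets $\Omega_n$.

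Let $\mathcal H_n$ be the closed subspace of audible functionals in $L^1(\Omega_n)$. By Proposition~\ref{P:exp}(ii) and a diagonal choice of windows, there are audible $\tilde V_L$ with $V_L-\tilde V_L\to0$ in measure on $\Omega_n$. For fixed $b>0$, it follows that $V_L^2\wedge b-\tilde V_L^2\wedge b\to0$ in $L^1(\Omega_n)$. By the $L^4$ bound, $V_L^2-V_L^2\wedge b$ has $L^1(\Omega_n)$ norm at most $C/b$. So the distance from $V_L^2$ to $\mathcal H_n$ tends to zero.

A closed subspace is weakly closed. By Proposition~\ref{P:var}, therefore, $\varsigma^2\sQ(f)\in\mathcal H_n$. Since $\varsigma>0$ and $n$ is arbitrary, $\sQ(f)$ is audible.
\end{proof}

\section{Reconstruction (Proof of Theorems~\ref{T:03} and~\ref{T:01})}\label{S:recon}

Profile and overlap are sums over all branches at a given height, and it remains to separate the branches. We do this by means of the \emph{labels}
\[
 \theta_b(y):=\int|y\wedge y'|\,\ell^b(\dd y'),\qquad b>0,\ y\in T .
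\]
The function $\theta_b$ is continuous on $T$ and constant on each subtree above level $b$. The labels play a role similar to that of spatial positions when a genealogy is recovered from a superprocess; compare \cite{BP94}.

\begin{lemma}[Labels separate subtrees]\label{L:sep}
Fix $b>0$. For $\bN$-a.e.\ $T$, the function $\theta_b$ takes different values on different subtrees above level $b$.
\end{lemma}

\begin{proof}
By scaling it is enough to treat almost every $b$. Subtrees have positive mass, and only countably many levels contain a branch point. So it suffices to show that $\theta_b(y)\ne\theta_b(y')$ for $\bM$-a.e.\ $(T,y,y')$ and almost every $b$ with $|y\wedge y'|<b<\min(|y|,|y'|)$.

We use (S5), and let $x_i$ denote the height in $T$ at which $\cB_i$ is attached. For almost every $b$, the measure $\ell^b$ does not charge the legs. Then
\[
 \theta_b(y)-\theta_b(y')=\sum_{\text{leg }1}(x_i-a_0)\,\ell^b(\cB_i)-\sum_{\text{leg }2}(x_i-a_0)\,\ell^b(\cB_i).
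\]
Here $\ell^b(\cB_i)$ is the level mass of $\cB_i$ at its own height $b-x_i$. Given the lengths, the two sums are independent Poisson sums. By \eqref{e:bush}, $\bn(\ell^t\ne0)=c/t$. So the L\'evy measure of the first sum has total mass $\int_{a_0}^bc(b-x)^{-1}\dd x=\infty$. An infinitely divisible law with infinite L\'evy measure has no atoms \cite[Theorem~27.4]{Sat99}. Hence the difference is almost surely non-zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:03}]
Call a functional \emph{known} if it is measurable with respect to the completed $\sigma$-field in the theorem. Put $Z_a:=\ell^a(T)$ and $Q(a,b):=\int\theta_b\,\dd\ell^a$. Then
\[
 \sP(f)=\int_0^\infty f(a)Z_a\,\dd a,\qquad \sQ(f)=\int_0^\infty\!\!\int_0^\infty f(a)f(b)\,Q(a,b)\,\dd a\,\dd b .
\]
By (S2), $Z$ is right-continuous, and $Q$ is symmetric and jointly right-continuous. By polarization, the functions $Z$ and $Q$ are therefore known.

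\emph{Step 1: Reading the labels.} Fix $0<b_1<\dots<b_l<a$, put $\theta:=(\theta_{b_1},\dots,\theta_{b_l})$, and let
\[
 \Lambda(b_1,\dots,b_l;a):=\{\theta(y):\ |y|>a\}\subset\R^l .
\]
This set is finite, because only finitely many subtrees above level $b_l$ reach height $a$. We claim that it is known.

Suppose $\alpha<2$. By (S2), $Z$ jumps at $t$ exactly when there is a branch point $v$ at height $t$, and then
\[
 \theta_{b_i}(v)=\frac{Q(t,b_i)-Q(t-,b_i)}{Z_t-Z_{t-}} .
\]
Branch points are dense, and $\theta$ is locally constant on $\{|y|>a\}$. So the jumps at heights $t>a$ yield all of $\Lambda$.

Suppose $\alpha=2$. We may condition on the known event $\{h>a\}$. For a polynomial $g$ on $\R^l$ and $t\ge a$, put
\[
 Z^g_t:=\int g(\theta)\,\dd\ell^t=\sum_Sg(\theta|_S)\,\ell^t(S).
\]
The sum runs over the subtrees $S$ above level $b_l$ that reach height $a$. Condition on the tree below level $a$. Then the coefficients $g(\theta|_S)$ are fixed and, by (S2), the processes $(\ell^t(S))_{t\ge a}$ are independent Feller diffusions. Hence, for polynomials $g$ and $\tilde g$,
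\[
 \langle Z^g,Z^{\tilde g}\rangle_t=2\int_a^tZ_s^{g\tilde g}\,\dd s .
\]
The covariation is a limit in probability of functions of the two paths. So the polynomials $g$ for which $Z^g$ is known form an algebra. It contains the constants and the coordinate functions, since $Z$ and $Q$ are known. Thus it contains all polynomials. It follows that the image of $\ell^a$ under $\theta$ is known, being a finitely supported measure with known moments. By (S2), almost surely $\ell^a(S)>0$ exactly when $S$ extends beyond height $a$. So the support of this measure is $\Lambda$, and the claim follows.

\emph{Step 2: Assembling the tree.} For $\delta>0$, consider the known finite set of words
\[
 \mathcal W_\delta:=\{\emptyset\}\cup\bigcup_{l\ge1}\Lambda\big(\delta,2\delta,\dots,l\delta;(l+1)\delta\big).
\]
It is closed under taking prefixes. Join each non-empty word to its longest proper prefix by an edge of length $\delta$, and root the resulting tree at $\emptyset$.

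Map $y\in T$ to the word $(\theta_\delta(y),\dots,\theta_{l\delta}(y))$, where $l\ge1$ is maximal with $(l+1)\delta<|y|$, and to $\emptyset$ if there is no such $l$. This map is onto $\mathcal W_\delta$. By Lemma~\ref{L:sep}, if $|y|,|y'|>i\delta$, then $\theta_{i\delta}(y)=\theta_{i\delta}(y')$ exactly when $|y\wedge y'|>i\delta$. So the map changes $|y|$ and $|y\wedge y'|$ by at most $2\delta$, and distances by at most $8\delta$. Letting $\delta\to0$ along a sequence, we obtain $(T,r,\rho)$ as a Gromov--Hausdorff limit of known trees. Finally, by (S2), $\nu$ is a measurable function of $(T,r,\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:01}]
By Theorems~\ref{T:02} and~\ref{T:03}, and since $\mathbb T$ is Polish, there is a Borel map $\Phi_0$ with $\Phi_0(\mm(T))=T$ for $\bN$-a.e.\ $T$. By (S1) and Fubini's theorem, there is $t_0>0$ such that $\Phi_0(\mm(t_0\cdot\cT))=t_0\cdot\cT$ almost surely. We have $m_0=\sigma$ and $m_i(t\cdot T)=t^{d+iw}m_i(T)$. So we may define $\Phi$ by rescaling the data to total mass $t_0^d$, applying $\Phi_0$, and scaling back.
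\end{proof}

\section{Random walks on graphs (Proof of Theorem~\ref{T:04})}\label{S:graphs}

The map $\Phi$ is only measurable, so it cannot be applied directly to the data of an approximating graph. We restrict it to a compact set on which it is continuous.

\begin{proof}[Proof of Theorem~\ref{T:04}]
Extend \eqref{e:data} to all compact rooted metric measure spaces by replacing $|x\wedge y|$ with
\[
 \tfrac12\big(r(\rho,x)+r(\rho,y)-r(x,y)\big).
\]
Then $\mm$ is continuous from $d_{\rm GHP}$ to the product topology. For the resistance metric of a graph, this kernel is the Green kernel of the walk killed at $\rho$. So the derivation of \eqref{e:green} applies to the walk with holding times of mean one. For the unscaled graph and small $q>0$ it gives
\[
 \deg(\rho_n)\Big(\sum_{i\ge0}(1+q)^{-i-1}P_n^i(\rho_n,\rho_n)\Big)^{-1}=q\sum_{i\ge0}(-q)^im_i .
\]
Hence the observations in the theorem determine $\mm(\mathcal X_n)$.

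Let $\varepsilon>0$. By Theorem~\ref{T:01} and inner regularity, there is a compact set $\mathcal K\subset\mathbb T$ on which $\mm$ is injective and such that $\PP(\varrho\cdot\cT\in\mathcal K)>1-\varepsilon$. The inverse of $\mm|_{\mathcal K}$ is continuous. Fix a metric for the product topology, and let $\hat{\mathcal X}_n$ be a point of $\mathcal K$ whose image under $\mm$ is closest to $\mm(\mathcal X_n)$, chosen as a function of $\mm(\mathcal X_n)$. There are only countably many finite graphs, so this choice is measurable.

By Skorokhod's representation theorem we may assume that $\mathcal X_n\to\varrho\cdot\cT$ almost surely. If the limit lies in $\mathcal K$, then $\mm(\hat{\mathcal X}_n)\to\mm(\varrho\cdot\cT)$, and hence $\hat{\mathcal X}_n\to\varrho\cdot\cT$. Therefore
\[
 \limsup_{n\to\infty}\PP\big(d_{\rm GHP}(\hat{\mathcal X}_n,\mathcal X_n)>\varepsilon\big)\le\varepsilon .
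\]
Letting $\varepsilon=\varepsilon_n$ tend to zero sufficiently slowly gives the maps $\Phi_n$.
\end{proof}

\end{document}
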